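# Ring waves on shallow water: the cylindrical KdV equation from the free-surface Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cylindrical Korteweg–de Vries (cKdV) equation governs the far field of the three-dimensional gravity water wave problem. The initial disturbance is an arbitrary Schwartz profile of height $\varepsilon$ and width $1/\varepsilon$. No symmetry, zero-mass condition or smallness of the energy is assumed. In the shallow-water time variable, the solution exists up to time $T/\varepsilon^2$ for every fixed $T$, whereas the known lifespan is $O(1/\varepsilon)$. Its far field is described, with error $O(\varepsilon)$, by the cKdV solution whose initial value is the Friedlander radiation field of the data. We also treat ring-shaped data of arbitrary mass, prove the $r^{-2/3}$ amplitude law for solitary ring waves, and justify Johnson's cylindrical KP equation.

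## 1. Introduction

### 1.1. The problem

Consider irrotational gravity waves of length $1/\varepsilon$ and height $\varepsilon$ on water of depth 1. With lengths measured in wavelengths, the fluid occupies
$$\Omega_t=\{(x,y)\in\mathbb R^2\times\mathbb R:\ -\varepsilon<y<\varepsilon^2\zeta(t,x)\}.$$
Let $\Phi$ be harmonic in $\Omega_t$, with $\Phi_y=0$ on the bottom and trace $\psi$ on the surface. Put
$$G\psi=G[\zeta]\psi=\varepsilon^{-1}(\Phi_y-\varepsilon^2\nabla\zeta\cdot\nabla\Phi)\big|_{y=\varepsilon^2\zeta},\qquad \nabla=\nabla_x .$$
The free-surface Euler equations are equivalent to
$$\zeta_t=G\psi,\qquad \psi_t+\zeta+\frac\varepsilon2|\nabla\psi|^2-\frac{\varepsilon^3}2\,\frac{(G\psi+\varepsilon\nabla\zeta\cdot\nabla\psi)^2}{1+\varepsilon^4|\nabla\zeta|^2}=0. \tag{1.1}$$
This is the standard system [12] with nonlinearity parameter $\varepsilon$ and shallowness parameter $\mu=\varepsilon^2$. This relation balances the two effects for a localized source. A ring decays like $r^{-1/2}$, so nonlinearity acts at distance $\varepsilon^{-2}$, while dispersion acts at distance $\mu^{-1}$.

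Write
$$x=r\omega,\quad \omega=(\cos\theta,\sin\theta),\quad q=r-t,\quad \tau=\varepsilon^2t,\quad \mathbf e=(1,\omega).$$
The formal theory of Iordansky [8], Miles [13] and Johnson [10] predicts $\zeta\approx\varepsilon H(\tau,q,\theta)$, where $H$ solves the cKdV equation
$$H_\tau+\frac{H}{2\tau}+\frac32HH_q+\frac16H_{qqq}=0. \tag{1.2}$$
Equivalently, $A=\tau^{1/2}H$ solves
$$A_\tau+\tfrac32\tau^{-1/2}AA_q+\tfrac16A_{qqq}=0. \tag{1.3}$$
It also predicts that solitary rings decay like $r^{-2/3}$ [11]; see [20] for experiments.

### 1.2. Previous results

The planar KdV approximation of water waves was justified by Craig [3] and by Schneider and Wayne [17]. Alvarez-Samaniego and Lannes [2] justified the Boussinesq, Green–Naghdi and KP models in two horizontal dimensions. Their existence time for (1.1) is $O(1/\varepsilon)$, too short for (1.2) to act. Starting from a ring of radius $\varepsilon^{-2}$ does not help, because after normalizing its height its Sobolev norms are of size $1/\varepsilon$.

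Wang [19] proved global existence over a flat bottom for data that are small in a weighted norm dominating the energy. The data below have arbitrarily large energy, in physical units as well. Pilod, Selberg, Taki and Tesfahun [15] exceeded the time $1/\varepsilon$ for a Whitham–Boussinesq model when $\varepsilon\ll\sqrt\mu$, and left the water wave equations open.

To our knowledge, the only approximation theorem for cKdV is that of Hornick, Pelinovsky and Schneider [7]. It concerns a Boussinesq equation that is ill posed in time, with $r$ as the evolution variable. It requires radial symmetry, zero mean, and a starting radius already in the far field. They also show that the classical explicit solitary solutions of cKdV are not in $L^2$, so their theorem does not cover them. They propose a justification for a well-posed initial value problem, followed by the study of azimuthal perturbations through the cylindrical KP equation.

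### 1.3. Results

We write $\|\cdot\|_\sigma$ and $|\cdot|_\sigma$ for the norms of $H^\sigma(\mathbb R^2)$ and $W^{\sigma,\infty}(\mathbb R^2)$. Let
$$\mathcal X=\{f(q,\theta):\ \langle q\rangle^{3/4}\partial_q^j\partial_\theta^lf\in L^2(\mathbb R\times S^1)\text{ for all }j,l\}.$$
Equation (1.3) has global forward solutions in $\mathcal X$, even from $\tau=0$ (Lemma 5.1). Fix $\chi\in C_c^\infty((\frac12,\frac32))$ equal to 1 near 1, and set
$$Jf(t,x)=\chi(r/t)\,r^{-1/2}f(r-t,\theta).$$
Profiles depending on $\tau$ are evaluated at $\tau=\varepsilon^2t$.

Given real $\zeta_0,\psi_0\in\mathcal S(\mathbb R^2)$, let $U_{\rm lin}=(\zeta_{\rm lin},\nabla\psi_{\rm lin})$ be given by the solution of $\zeta_t=-\Delta\psi$, $\psi_t=-\zeta$ with these data. With the Radon transform $\mathcal Rf(p,\theta)=\int_{x\cdot\omega=p}f$, its radiation field is
$$F=\partial_q\Psi_0,\qquad \Psi_0(q,\theta)=-\frac1{2\sqrt2\,\pi}\int_q^\infty\frac{(\mathcal R\zeta_0+\partial_p\mathcal R\psi_0)(p,\theta)}{\sqrt{p-q}}\,dp. \tag{1.4}$$

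**Theorem 1 (localized disturbances).** Let $\zeta_0,\psi_0\in\mathcal S(\mathbb R^2)$, and let $A$ solve (1.3) with $A(0)=F$. Fix $T>0$ and $\sigma\in\mathbb N$. For all small $\varepsilon$, the solution of (1.1) with data $(\zeta_0,\psi_0)$ exists and is smooth on $[0,T/\varepsilon^2]$. For $1\le t\le T/\varepsilon^2$,
$$\|(\zeta,\nabla\psi)-U_{\rm lin}-J(A-F)\,\mathbf e\|_\sigma\le C\varepsilon, \tag{1.5}$$
$$\|(\zeta,\nabla\psi)-(JA)\,\mathbf e\|_\sigma\le C(\varepsilon+t^{-3/4}). \tag{1.6}$$
Moreover, for each fixed $\tau_0>0$,
$$\sup_{r\ge t/4}|\zeta(t,x)-\varepsilon H(\varepsilon^2t,r-t,\theta)|\le C\varepsilon^{3/2},\qquad \tau_0\le\varepsilon^2t\le T. \tag{1.7}$$
The constants are independent of $\varepsilon$ and $t$.

For nonzero data and large $t$, the main term $JA$ has $L^2$ norm of order 1.

**Theorem 2 (rings of arbitrary mass).** Let $0<\tau_0<T$ and $F\in\mathcal X$, and let $A$ solve (1.3) with $A(\tau_0)=F$. At $t_0=\tau_0/\varepsilon^2$ take $H^\infty$ data satisfying
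$$\|(\zeta,\nabla\psi)-(JF)\mathbf e\|_\sigma\le C_\sigma\varepsilon\quad\text{for all }\sigma.$$
One such choice is
$$\zeta=JF,\qquad\psi=J\Psi_0,\qquad\Psi_0=-\int_q^\infty F. \tag{1.8}$$
Then, for each $\sigma$ and all small $\varepsilon$, the solution exists on $[t_0,T/\varepsilon^2]$ and $\|(\zeta,\nabla\psi)-(JA)\mathbf e\|_\sigma\le C\varepsilon$. For the data (1.8), estimate (1.7) also holds.

Let $S_b(q)=b\operatorname{sech}^2(\sqrt{3b}\,q/2)$ be the KdV solitary wave of height $b$.

**Theorem 3 (the $r^{-2/3}$ law).** For every $T>1$ there are $b_0$ and $C$ with the following property. For each $b\ge b_0$ there are a function $X(\tau)$ and a neighbourhood $\mathcal U$ of $S_b$ in $\mathcal X$ such that, for $F\in\mathcal U$ and $\varepsilon$ small enough, the solution with data (1.8) at $t_0=\varepsilon^{-2}$ satisfies
$$\sup_{r\ge t/4}\left|\varepsilon^{-1}\zeta(t,x)-S_{b\tau^{-2/3}}\big(r-t-X(\tau)\big)\right|\le Cb^{1/4},\qquad1\le\tau\le T .$$

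Thus the ring stays solitary while its radius grows by any prescribed factor, and its height follows the $r^{-2/3}$ law with relative error $O(b^{-3/4})$. The perturbations in $\mathcal U$ need not be radial.

So far $\theta$ is only a parameter. Different directions interact when the ring varies on the angular scale $\Theta=\theta/\varepsilon$. The predicted equation is then Johnson's [10]:
$$\Big(H_\tau+\frac H{2\tau}+\frac32HH_q+\frac16H_{qqq}\Big)_q+\frac{H_{\Theta\Theta}}{2\tau^2}=0 .$$
We use its potential form, in which $H=\tau^{-1/2}\Psi_q$:
$$\Psi_\tau+\tfrac34\tau^{-1/2}\Psi_q^2+\tfrac16\Psi_{qqq}+\frac Z{2\tau^2}=0,\qquad Z_q=\Psi_{\Theta\Theta}. \tag{1.9}$$

**Theorem 4 (Johnson's equation).** Let $\tau_0>0$, and let $\Psi$ solve (1.9) with $\Psi,\ q\Psi_q,\ Z\in C([\tau_0,T];H^\infty(\mathbb R\times S^1))$. Let $1/\varepsilon\in\mathbb N$, and let $J$ evaluate profiles at $\Theta=\theta/\varepsilon$. For each $\sigma$ and all small $\varepsilon$, the solution of (1.1) with data $(J\Psi_q,J\Psi)$ at $t_0=\tau_0/\varepsilon^2$ exists on $[t_0,T/\varepsilon^2]$, and
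$$\|(\zeta,\nabla\psi)-(J\Psi_q)\mathbf e\|_\sigma\le C\varepsilon .$$

Such profiles exist locally in $\tau$ for all data in this class (Section 6).

### 1.4. Method and quoted results

The main step is an energy inequality for (1.1), uniform in $\varepsilon$, with growth rate $\varepsilon|(\zeta,\nabla\psi)|_k+\varepsilon^2$. For a wave decaying like $t^{-1/2}$, this rate has bounded integral on $[0,T/\varepsilon^2]$. We use Alinhac's good unknown, as in [12]. Wang proved an inequality with $L^\infty$ control norms at fixed depth (see [19]). Here we must control derivatives on the scale of the wavelength rather than the depth.

We then compare with a profile constructed in the manner of John [9] and Hörmander [6] for quasilinear wave equations. A Strichartz estimate for the error closes the argument.

Besides standard product and commutator inequalities and the classical energy method, we use the following results. Put
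$$W=\frac{G\psi+\varepsilon\nabla\zeta\cdot\nabla\psi}{1+\varepsilon^4|\nabla\zeta|^2},\quad V=\nabla\psi-\varepsilon^3W\nabla\zeta,\quad D_t=\partial_t+\varepsilon V\cdot\nabla,\quad a=1+\varepsilon^3D_tW .$$
Then $\nabla_{x,y}\Phi=(V,\varepsilon W)$ on the surface, $G\psi=W-\varepsilon V\cdot\nabla\zeta$, and $D_t\zeta=W$. The function $a$ is the Taylor coefficient.

**(F1)** Fix $\varepsilon$. Data in $H^\infty$ with positive depth and $\inf a>0$ give a unique local $H^\infty$ solution. Differences of such solutions obey Lipschitz estimates in Sobolev norms, with constants depending on higher norms [1]. The solution continues as long as the depth and $a$ stay bounded below and $(\zeta,\psi,V,W)$ stays bounded in $H^4$ [16, Theorem 1.4].

**(F2)** The energy $\|\zeta\|_0^2+\langle G\psi,\psi\rangle$ is conserved. The derivative of $G[\zeta]\psi$ with respect to $\zeta$ in the direction $\eta$ is [12]
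$$dG(\eta)\psi=-\varepsilon^3G(W\eta)-\varepsilon\operatorname{div}(V\eta). \tag{1.10}$$

**(F3)** $\|e^{it|D|}f\|_{L^6(\mathbb R^{1+2})}\le C\|f\|_{\dot H^{1/2}}$ [18].

**(F4)** With $F$ as in (1.4), $\|U_{\rm lin}(t)-r^{-1/2}F(r-t,\theta)\mathbf e\|_0\to0$ as $t\to\infty$ [4], [6, §6.2].

**(F5)** Let $Q=\frac{3c}2\operatorname{sech}^2(\sqrt c\,x/2)$. The quadratic form of $-\partial_x^2+c-2Q$ is coercive in $H^1(\mathbb R)$ on $\{Q,Q'\}^\perp$ [21].

## 2. The Dirichlet–Neumann operator

Let $\Lambda=\langle\varepsilon D\rangle$ and $P=|D|\tanh(\varepsilon|D|)$. The operator $G_0=G[0]=P/\varepsilon$ has symbol comparable to $|\xi|^2/\langle\varepsilon\xi\rangle$.

**Lemma 2.1.** If $\varepsilon\|\zeta\|_3$ is small, then $G=\sum_{n\ge0}\varepsilon^nG_n(\zeta)$, where
$$\widehat{G_n(\zeta)f}(\xi)=\int_{\xi_0+\dots+\xi_n=\xi}g_n\,\hat f(\xi_0)\prod_{i=1}^n\hat\zeta(\xi_i),\qquad |g_n|\le C^{n+1}\frac{|\xi|\,|\xi_0|}{\langle\varepsilon\xi\rangle}\prod_{i=1}^n\langle\varepsilon\xi_i\rangle. \tag{2.1}$$
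Here $C$ is absolute. Moreover $\langle Gf,f\rangle\approx\langle G_0f,f\rangle$.

*Proof.* Flatten the domain by $y=-\varepsilon+\varepsilon hz$, where $h=1+\varepsilon\zeta$ and $0<z<1$. Put $\nabla^\varepsilon=(\nabla,\varepsilon^{-1}\partial_z)$. The form $\varepsilon^{-1}\int_\Omega|\nabla_{x,y}\Phi|^2$ becomes $\int(I+\mathcal M)\nabla^\varepsilon\phi\cdot\nabla^\varepsilon\phi\,dx\,dz$, with
$$I+\mathcal M=\begin{pmatrix}hI_2&-z\varepsilon^2\nabla\zeta\\-z\varepsilon^2\nabla\zeta^{T}&(1+z^2\varepsilon^4|\nabla\zeta|^2)/h\end{pmatrix}.$$
Since $\mathcal M$ is uniformly small, Dirichlet's principle gives the last assertion. Also $\mathcal M=\sum_{n\ge1}\varepsilon^n\mathcal M_n$, where $\mathcal M_n$ is a homogeneous polynomial of degree $n$ in $(\zeta,\varepsilon\nabla\zeta)$ whose symbol is bounded by $C\prod\langle\varepsilon\xi_i\rangle$.

Let $\kappa=\varepsilon|\xi|$. The flat harmonic extension $f^0$ of $f$ has symbol $\cosh(\kappa z)/\cosh\kappa$. The symbol of $f\mapsto\nabla^\varepsilon f^0$ is therefore bounded by $C|\xi|e^{-\kappa(1-z)}$. Its $L^\infty_z$ norm is at most $C|\xi|$, and its $L^1_z$ norm is at most $C|\xi|/\langle\kappa\rangle$.

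Let $\Pi$ be the $L^2$-orthogonal projection onto the fields $\nabla^\varepsilon\phi$ with $\phi|_{z=1}=0$. The true harmonic extension $\phi$ of $f$ satisfies $\nabla^\varepsilon\phi+\Pi\mathcal M\nabla^\varepsilon\phi=\nabla^\varepsilon f^0$. Hence
$$\langle(G-G_0)f,v\rangle=\int\mathcal M(I+\Pi\mathcal M)^{-1}\nabla^\varepsilon f^0\cdot\nabla^\varepsilon v^0\,dx\,dz. \tag{2.2}$$

At frequency $\xi$, the projection acts by
$$\Pi(\xi)\mathbf f(z)=(i\varepsilon\xi,\partial_z)\int_0^1(-i\varepsilon\xi\,g,\ \partial_{z'}g)\cdot\mathbf f(z')\,dz',$$
where
$$g(z,z')=\frac{\cosh(\kappa\min(z,z'))\,\sinh(\kappa(1-\max(z,z')))}{\kappa\cosh\kappa}.$$
The jump of $\partial_{z'}g$ on the diagonal contributes the projection onto the vertical component. The remaining kernel is bounded by $C\kappa e^{-\kappa|z-z'|}$. Thus $\Pi(\xi)$ is bounded on $L^\infty(0,1)$, uniformly in $\xi$ and $\varepsilon$.

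Expand (2.2) in a Neumann series. There are $2^{n-1}$ terms of degree $n$. In the symbol of each term, estimate the factor coming from $v^0$ in $L^1_z$ and everything else in $L^\infty_z$. This gives (2.1). ∎

We use (2.1) with Young's inequality, placing the factor of largest frequency in $L^2_\xi$ and the others in $L^1_\xi$. Since $|\xi|/\langle\varepsilon\xi\rangle$ increases with $|\xi|$, for bounded $\|\zeta\|_3$ and small $\varepsilon$ we get
$$\|Gf\|_\sigma\lesssim\|\Lambda^{-1}\nabla f\|_{\sigma+1}+\|\zeta\|_{\sigma+1}\|\nabla f\|_2,\qquad\sigma\ge0. \tag{2.3}$$

Define
$$\|f\|_Y^2=\|f\|_0^2+\langle G_0f,f\rangle\approx\|\Lambda^{-1/2}f\|_1^2 .$$
For bounded $\|\zeta\|_4$ and small $\varepsilon$,
$$\|f\|_Y\lesssim\|f\|_1,\qquad\|bf\|_Y\lesssim|b|_1\|f\|_Y,\qquad\varepsilon\|Gf\|_Y\lesssim\|\nabla f\|_Y. \tag{2.4}$$
The second bound follows by using $bf^0$ as a competitor in Dirichlet's principle. The third follows from (2.1), the bound $\varepsilon|\xi|\le\langle\varepsilon\xi\rangle$, and Peetre's inequality for the weight $\langle\xi\rangle\langle\varepsilon\xi\rangle^{-1/2}$.

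## 3. The energy inequality

Fix $N\ge60$, $s=N-10$ and $k=N-20$. For an $H^\infty$ solution of (1.1), set
$$\zeta_\alpha=\partial^\alpha\zeta,\qquad\psi_\alpha=\partial^\alpha\psi-\varepsilon^3W\partial^\alpha\zeta,\qquad\mathcal E(\eta,\varphi)=\langle a\eta,\eta\rangle+\langle G\varphi,\varphi\rangle,$$
$$\mathcal N^2=\|\zeta\|_0^2+\langle G\psi,\psi\rangle+\sum_{1\le|\alpha|\le N}\mathcal E(\zeta_\alpha,\psi_\alpha),\qquad m(t)=|(\zeta,\nabla\psi)|_k+\varepsilon .$$

**Proposition 3.1.** Suppose $\|(\zeta,\nabla\psi)\|_s\le M$ and $\varepsilon\le\varepsilon_0(M,N)$. Then $a\ge\frac12$, and
$$\|(\zeta,\nabla\psi,V,W)\|_{N-1}\lesssim\mathcal N\lesssim\|(\zeta,\nabla\psi)\|_{N+1},\qquad\frac d{dt}\mathcal N^2\lesssim\varepsilon m\,\mathcal N^2 .$$
The constants depend only on $M$ and $N$.

The constants do not depend on $\mathcal N$, which is what will allow $T$ to be arbitrary. In the Leibniz sums below we omit binomial coefficients, and we estimate the factor carrying fewer derivatives in $W^{1,\infty}$.

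*Proof.* **Step 1: basic bounds.** By (2.3), $\|(V,W)\|_{s-1}\lesssim1$, and so $|V|_k\lesssim m$. The equations bound $(\zeta_t,\nabla\psi_t)$ in $H^{s-2}$. Differentiating the series (2.1) and the equations in time, we bound in turn $(V_t,W_t)$ in $H^{s-3}$, $(\zeta_{tt},\nabla\psi_{tt})$ in $H^{s-4}$, and $W_{tt}$ in $H^{s-5}$. Hence
$$|a-1|_0+|D_ta|_0\lesssim\varepsilon^3. \tag{3.1}$$

The symbol of $|D|\Lambda^{-1}$ is bounded both by $1/\varepsilon$ and by a multiple of the symbol of $G_0^{1/2}$. Apply this operator to $\psi$ and to $\partial^\alpha\psi=\psi_\alpha+\varepsilon^3W\zeta_\alpha$. This gives $\|\Lambda^{-1}\nabla\psi\|_N\lesssim\mathcal N$. With (2.3) and the tame product estimate we obtain
$$\|\zeta\|_N+\|\Lambda^{-1}\nabla\psi\|_N+\|(\nabla\psi,V,W)\|_{N-1}+\sum_{1\le|\alpha|\le N}\|\psi_\alpha\|_Y\lesssim\mathcal N. \tag{3.2}$$
The upper bound for $\mathcal N$ follows from $\langle Gf,f\rangle\lesssim\|\nabla f\|_0^2$.

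**Step 2: the linearized system.** Suppose
$$\eta_t+\varepsilon\operatorname{div}(V\eta)-G\varphi=R,\qquad D_t\varphi+a\eta=S. \tag{3.3}$$
We claim that $\mathcal E=\mathcal E(\eta,\varphi)$ satisfies
$$\frac d{dt}\mathcal E\lesssim\varepsilon m\,\mathcal E+(\|R\|_0+\|S\|_Y)\,\mathcal E^{1/2}. \tag{3.4}$$

Let $\tilde\varphi$ be the harmonic extension of $\varphi$, so that $\langle G\varphi,\varphi\rangle=\varepsilon^{-1}\int_\Omega|\nabla_{x,y}\tilde\varphi|^2$. The domain is transported by the divergence-free field $\varepsilon\nabla_{x,y}\Phi$. The transport theorem and Green's formula give
$$\frac d{dt}\langle G\varphi,\varphi\rangle=2\langle G\varphi,D_t\varphi\rangle-2\int_\Omega\nabla_{x,y}^2\Phi(\nabla_{x,y}\tilde\varphi,\nabla_{x,y}\tilde\varphi).$$
Therefore
$$\frac d{dt}\mathcal E=\int(D_ta-\varepsilon a\operatorname{div}V)\eta^2+2\langle a\eta,R\rangle+2\langle G\varphi,S\rangle-2\int_\Omega\nabla_{x,y}^2\Phi(\nabla_{x,y}\tilde\varphi,\nabla_{x,y}\tilde\varphi).$$

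On the surface,
$$(\partial_j+\varepsilon^2\partial_j\zeta\,\partial_y)\nabla_{x,y}\Phi=\partial_j(V,\varepsilon W),\qquad\Phi_{yy}=-\Delta\Phi .$$
Hence $|\nabla^2_{x,y}\Phi|\lesssim m$ there. Reflect $\Phi$ evenly across the bottom and apply the maximum principle to its second derivatives. The same bound then holds throughout $\Omega$, so the last integral is $O(\varepsilon m\langle G\varphi,\varphi\rangle)$. With (3.1), this proves (3.4).

It remains to show that, for $1\le|\alpha|\le N$, the pair $(\zeta_\alpha,\psi_\alpha)$ solves (3.3) with
$$\|R_\alpha\|_0+\|S_\alpha\|_Y\lesssim\varepsilon m\mathcal N. \tag{3.5}$$

**Step 3: the first remainder.** By (1.10),
$$R_\alpha=\partial^\alpha(G\psi)-G\partial^\alpha\psi-dG(\partial^\alpha\zeta)\psi=\sum_{n\ge1}\varepsilon^nR_{\alpha,n},$$
where $R_{\alpha,n}$ has symbol $i^{|\alpha|}g_n\cdot(\xi^\alpha-\sum_{j=0}^n\xi_j^\alpha)$. If $\xi_*$ is the largest of $\xi_0,\dots,\xi_n$, then
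$$\Big|\xi^\alpha-\sum_j\xi_j^\alpha\Big|\le C_N^n\,|\xi_*|^{|\alpha|-1}\sum_{j\ne*}|\xi_j| .$$
We estimate $R_{\alpha,n}$ in $H^{N-|\alpha|}$ using (2.1). If the largest frequency falls on $\zeta$, its factor $\langle\varepsilon\xi_*\rangle$ is cancelled, and it costs $\|\zeta\|_N$. If it falls on $\psi$, it costs $\|\Lambda^{-1}\nabla\psi\|_N$. Every other factor costs at most $CM$. Thus $\|R_{\alpha,n}\|_{N-|\alpha|}\le C(M,N)^n\mathcal N$, and
$$\|R_\alpha\|_{N-|\alpha|}\lesssim\varepsilon\mathcal N,\qquad\|R_\alpha-\varepsilon R_{\alpha,1}\|_0\lesssim\varepsilon^2\mathcal N. \tag{3.6}$$

The term $R_{\alpha,1}$ is a sum of terms $G_1(f)g$ with $f=\partial^\beta\zeta$, $g=\partial^{\alpha-\beta}\psi$ and $0<\beta<\alpha$. By (1.10) at $\zeta=0$,
$$G_1(f)g=-\operatorname{div}(f\nabla g)-P(fPg)=-\nabla f\cdot\nabla g+f\,|D|^2\operatorname{sech}^2(\varepsilon|D|)g-[P,f]Pg .$$
The symbol of $P$ is uniformly Lipschitz and is at most $C\varepsilon|\xi|^2/\langle\varepsilon\xi\rangle$. In particular, $\|[P,f]\|_{L^2\to L^2}\lesssim\|\widehat{\nabla f}\|_{L^1}\lesssim\|f\|_3$.

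If $|\beta|\le N/2$, the second expression gives
$$\|G_1(f)g\|_0\lesssim(|f|_1+\varepsilon\|f\|_3)\|\Lambda^{-1}\nabla g\|_1\lesssim m\mathcal N .$$
If $|\beta|>N/2$, the first gives
$$\|G_1(f)g\|_0\lesssim\|f\|_1(|\nabla g|_1+\varepsilon\|\nabla g\|_4)\lesssim m\mathcal N .$$
This proves (3.5) for $R_\alpha$.

**Step 4: half a derivative more for the velocity.** We claim that
$$\|\partial^\gamma V\|_Y+\varepsilon\|\partial^\gamma W\|_Y\lesssim\mathcal N,\qquad|\gamma|\le N-1. \tag{3.7}$$
For $|\gamma|\le N-2$ this follows from (3.2). Let $|\gamma|=N-1$.

Differentiate $\nabla\psi=V+\varepsilon^3W\nabla\zeta$ and $G\psi=W-\varepsilon V\cdot\nabla\zeta$. In the second identity, use $\partial^\gamma(G\psi)=G\psi_\gamma-\varepsilon\operatorname{div}(V\zeta_\gamma)+R_\gamma$. We obtain
$$\partial^\gamma V_j+\varepsilon^3\partial_j\zeta\,\partial^\gamma W=\psi_{\gamma+e_j}-\varepsilon^3\sum_{0<\beta<\gamma}\partial^\beta W\,\partial_j\zeta_{\gamma-\beta},$$
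$$\partial^\gamma W-\varepsilon\nabla\zeta\cdot\partial^\gamma V=G\psi_\gamma+R_\gamma-\varepsilon\zeta_\gamma\operatorname{div}V+\varepsilon\sum_{0<\beta<\gamma}\partial^\beta V\cdot\nabla\zeta_{\gamma-\beta}.$$
On each right side, all terms after the first are $O(\mathcal N)$ in $H^1$, by (3.2) and (3.6). Also $\partial_j\psi_\gamma=\psi_{\gamma+e_j}-\varepsilon^3\zeta_\gamma\partial_jW$, so (2.4) gives $\varepsilon\|G\psi_\gamma\|_Y\lesssim\mathcal N$. Hence
$$\|\partial^\gamma V\|_Y\lesssim\mathcal N+\varepsilon^3\|\partial^\gamma W\|_Y,\qquad\varepsilon\|\partial^\gamma W\|_Y\lesssim\mathcal N+\varepsilon^2\|\partial^\gamma V\|_Y .$$
Adding and absorbing proves (3.7).

**Step 5: the second remainder.** The second equation of (1.1) can be written
$$\psi_t-\varepsilon^3W\zeta_t+\zeta+\tfrac\varepsilon2|V|^2+\tfrac{\varepsilon^3}2W^2=0 .$$
Apply $\partial_j$ and substitute $\partial_jV=\nabla\partial_j\psi-\varepsilon^3W\nabla\partial_j\zeta-\varepsilon^3\partial_jW\nabla\zeta$. The terms containing $\partial_jW$ cancel because $D_t\zeta=W$. This leaves
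$$D_t\partial_j\psi-\varepsilon^3Wh_j+\partial_j\zeta=0,\qquad h_j:=D_t\partial_j\zeta=\partial_jW-\varepsilon\partial_jV\cdot\nabla\zeta. \tag{3.8}$$
Write $\alpha=\beta+e_j$ and apply $\partial^\beta$. Then $D_t\psi_\alpha+a\zeta_\alpha=S_\alpha$, where
$$S_\alpha=\sum_{0<\gamma\le\beta}\Big(\varepsilon^3\,\partial^\gamma W\,\partial^{\beta-\gamma}h_j-\varepsilon\sum_{l=1}^2\partial^\gamma V_l\ \psi_{\alpha-\gamma+e_l}\Big).$$

We apply (2.4), (3.2) and (3.7). In the first product, the factor with more derivatives is $O(\mathcal N/\varepsilon)$ in $Y$, and the other is $O(1)$ in $W^{1,\infty}$. In the second product, the corresponding bounds are $O(\mathcal N)$ and $O(m)$. Thus $\|S_\alpha\|_Y\lesssim(\varepsilon^2+\varepsilon m)\mathcal N$, which completes (3.5).

Summing (3.4) over $\alpha$ and using conservation of energy proves the proposition. ∎

## 4. From approximate to exact solutions

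For $U=(c,u)$ and $U'=(c',u')$ with values in $\mathbb R\times\mathbb R^2$, put
$$LU=(\operatorname{div}u,\nabla c),\qquad B(U,U')=\big(u\cdot\nabla c'+\tfrac12c\operatorname{div}u',\ u\cdot\nabla u'+\tfrac12c\nabla c'\big),$$
$$K=1+\tfrac{\varepsilon^2}6\Delta,\qquad\operatorname{Res}(U)=\partial_tU+KLU+\varepsilon B(U,U).$$
The operator $KL$ is skew-adjoint, and $B(U,\cdot)$ is a first-order operator with symmetric matrix coefficients.

**Proposition 4.1.** Let $I=[t_0,t_1]$ have length $O(\varepsilon^{-2})$. Let $U_a=(c_a,u_a)\in C^1(I;H^\infty)$ with $\operatorname{curl}u_a=0$, and suppose that for every $\sigma$
$$\sup_I\|U_a\|_\sigma+\varepsilon\int_I|U_a|_\sigma\,dt\le C_\sigma,\qquad\int_I\|\operatorname{Res}(U_a)\|_\sigma\,dt\le C_\sigma\varepsilon. \tag{4.1}$$
Take $H^\infty$ data with $\|(\zeta,\nabla\psi)(t_0)-U_a(t_0)\|_\sigma\le C_\sigma\varepsilon$ for every $\sigma$. Then, for each $\sigma$ and all small $\varepsilon$, the solution of (1.1) exists on $I$, and
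$$\sup_I\|(\zeta,\nabla\psi)-U_a\|_\sigma\lesssim\varepsilon. \tag{4.2}$$
If the data are Schwartz functions, then also
$$\sup_I\|\partial_\theta\zeta\|_0\lesssim\|\partial_\theta\zeta(t_0)\|_1+\|\nabla\partial_\theta\psi(t_0)\|_0. \tag{4.3}$$

*Proof.* Choose $N$ so that $s\ge\sigma$. A local solution exists by (3.1) and (F1). Let $e_0=(\zeta,\nabla\psi)-U_a$, and work on an interval on which
$$\|e_0(t)\|_s+\varepsilon\int_{t_0}^t|e_0|_k\,dt'\le1. \tag{4.4}$$
There Proposition 3.1 applies, and $\varepsilon\int m\,dt\lesssim1$. Gronwall's inequality gives $\mathcal N\lesssim1$.

*Reduction to the symmetric system.* Integrating (1.10) along $\lambda\zeta$, $0\le\lambda\le1$, and using (2.3), we get
$$G\psi=G_0\psi-\varepsilon\operatorname{div}(\zeta\nabla\psi)+O(\varepsilon^3)\quad\text{in }H^{N-3}.$$
Since $|\kappa^{-1}\tanh\kappa-(1-\kappa^2/6)^2|\lesssim\kappa^4$, we also have $G_0\psi=-K^2\Delta\psi+O(\varepsilon^4)$ in $H^{N-6}$. With $u=K\nabla\psi$ it follows that, in $H^s$,
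$$\zeta_t+K\operatorname{div}u+\varepsilon\operatorname{div}(\zeta u)=O(\varepsilon^3),\qquad u_t+K\nabla\zeta+\varepsilon u\cdot\nabla u=O(\varepsilon^3).$$
Let $c=2(\sqrt{1+\varepsilon\zeta}-1)/\varepsilon$, so that $\zeta=c+\varepsilon c^2/4$. Substitute, and divide the first equation by $1+\varepsilon c/2$. Then $U=(c,u)$ satisfies
$$\|\operatorname{Res}(U)\|_s\lesssim\varepsilon^3,\qquad\|U-(\zeta,\nabla\psi)\|_s\lesssim\varepsilon,\qquad|U-(\zeta,\nabla\psi)|_k\lesssim\varepsilon m. \tag{4.5}$$

*Size of the error.* The difference $e=U-U_a$ solves
$$\partial_te+KLe+\varepsilon\big(B(U_a,e)+B(e,U_a)+B(e,e)\big)=\operatorname{Res}(U)-\operatorname{Res}(U_a). \tag{4.6}$$
The energy estimate for symmetric hyperbolic systems gives
$$\frac d{dt}\|e\|_s\lesssim\varepsilon(|U_a|_{s+1}+|e|_1)\|e\|_s+\varepsilon^3+\|\operatorname{Res}(U_a)\|_s .$$
By (4.1), (4.4) and (4.5), the coefficient of $\|e\|_s$ has bounded integral. Hence $\|e\|_s+\|e_0\|_s\lesssim\varepsilon$.

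*Decay of the error.* Write (4.6) as $(\partial_t+L)e=f$. The bounds just obtained give $\int\|f\|_{k+2}\,dt\lesssim\varepsilon$. This includes the dispersive term, because $\varepsilon^2\int\|e\|_{k+5}\,dt\lesssim\varepsilon$.

The vector parts of $e$ and $f$ are curl-free. On such fields $e^{-tL}$ is a combination of $e^{\pm it|D|}$ and Riesz transforms. By (F3), Duhamel's formula and the embedding $W^{1,6}\subset L^\infty$, we get $(\int|e|_k^6\,dt)^{1/6}\lesssim\varepsilon$. Hölder's inequality and (4.5) now yield
$$\varepsilon\int|e_0|_k\,dt\lesssim\varepsilon\cdot(\varepsilon^{-2})^{5/6}\cdot\varepsilon+\varepsilon\lesssim\varepsilon^{1/3}.$$
So the left side of (4.4) is $O(\varepsilon^{1/3})$. The norm $\|\psi\|_0$ stays finite because $\psi_t$ is bounded in $L^2$. By continuity and (F1), the solution exists on all of $I$ and satisfies (4.2).

*Rotations.* Rotating a solution gives a solution. For Schwartz data and fixed $\varepsilon$, the Lipschitz estimate in (F1) bounds the difference quotients in the rotation angle. Hence $\partial_\theta\zeta,\partial_\theta\psi\in H^\infty$. Formula (1.10) and the computation of (3.8) apply to the derivative of any one-parameter family of solutions. So $(\partial_\theta\zeta,\ \partial_\theta\psi-\varepsilon^3W\partial_\theta\zeta)$ solves (3.3) with $R=S=0$, and (3.4) gives (4.3). ∎

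## 5. Proofs of Theorems 1 and 2

### 5.1. The profile equation

**Lemma 5.1.** For $\tau_0\ge0$ and $F\in\mathcal X$, equation (1.3) has a unique solution $A\in C([\tau_0,\infty);\mathcal X)$ with $A(\tau_0)=F$. On bounded intervals, $A$ depends continuously on $F\in\mathcal X$ in the uniform norm.

*Proof.* With $\lambda=\sqrt\tau$ the equation becomes
$$A_\lambda+3AA_q+\tfrac\lambda3A_{qqq}=0,$$
which has smooth coefficients. The energy method gives a unique local solution in $H^\infty(\mathbb R\times S^1)$. It suffices to bound this solution on intervals $[\tau_1,T]$ with $\tau_1>0$.

For fixed $\theta$, consider the first three KdV integrals, with suitable constants $c_1,c_2$:
$$I_0=\int H^2,\qquad I_1=\int(H_q^2-3H^3),\qquad I_2=\int(H_{qq}^2+c_1HH_q^2+c_2H^4).$$
By (1.2), $dI_j/d\tau=-I_j'(H)H/(2\tau)$. Thus $I_0$ is bounded. For $j=1,2$, once $H$ is bounded in $H^{j-1}(\mathbb R)$, the Gagliardo–Nirenberg inequalities give
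$$|dI_j/d\tau|\lesssim1+\|\partial_q^jH\|_{L^2}^2\lesssim I_j+C .$$
So $H$ is bounded in $H^2(\mathbb R)$, uniformly in $\theta$. This bounds $H_q$ pointwise, and the usual energy estimate then bounds all $q$-derivatives. The $\theta$-derivatives solve linear equations whose sources involve lower $\theta$-derivatives, and are bounded by induction.

For the weights, estimate $\int\langle q\rangle^b|\partial^\alpha A|^2$, using bounded truncations of the weight. The nonlinear term is controlled by the same weighted norms. The dispersive term contributes at most
$$C\int\langle q\rangle^{b-1}\big(|\partial^\alpha A|^2+|\partial_q\partial^\alpha A|^2\big).$$
Take first $b=\frac12$ for all $\alpha$, and then $b=\frac32$.

Continuous dependence follows from the $L^2$ estimate for differences and interpolation. ∎

Define
$$\Gamma(\tau)=-\int_{\tau_0}^\tau\Big(\tfrac34\tau'^{-1/2}A^2+\tfrac16A_{qq}\Big)\,d\tau' .$$
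Then $\Gamma_q=A-F$. In every seminorm of $\mathcal X$, $\Gamma=O(\tau^{1/2})$ and $\Gamma_\tau=O(\tau^{-1/2})$ for $\tau\le T$.

### 5.2. Calculus of ring profiles

In the rest of this section and in Section 6, $1\le t\le T/\varepsilon^2$, and $O(\delta)$ denotes a function of $x$ whose $H^\sigma$ norm is at most $C_\sigma\delta$ for every $\sigma$.

For $f,g$ in a bounded subset of $\mathcal X$,
$$Jf=O(1),\qquad|Jf|_\sigma\lesssim t^{-1/2},\qquad\nabla Jf=\omega Jf_q+O(t^{-1}), \tag{5.1}$$
$$Jf\,Jg=t^{-1/2}J(fg)+O(t^{-5/4}). \tag{5.2}$$
The rules (5.1) hold because $r\approx t$ on the support. Rule (5.2) follows from
$$|\chi(r/t)r^{-1/2}-t^{-1/2}|\lesssim t^{-1/2}\min(1,|q|/t)\le t^{-5/4}|q|^{3/4}. \tag{5.3}$$

Let $\nu\in\{\frac14,\frac12\}$, and suppose $U=(JA)\mathbf e+O(t^{\nu-1})$. Then $U=O(1)$ and $|U|_\sigma\lesssim t^{-1/2}$. By (5.1) and (5.2),
$$\Delta LU=(JA_{qqq})\mathbf e+O(t^{\nu-1}),\qquad B(U,U)=\tfrac32t^{-1/2}J(AA_q)\mathbf e+O(t^{\nu-3/2}).$$
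Since $\varepsilon t^{-1/2}=\varepsilon^2\tau^{-1/2}$ and $\varepsilon\lesssim t^{-1/2}$, this gives
$$\operatorname{Res}(U)=(\partial_t+L)U+\varepsilon^2J\Big(\tfrac32\tau^{-1/2}AA_q+\tfrac16A_{qqq}\Big)\mathbf e+O(\varepsilon t^{\nu-3/2}). \tag{5.4}$$

For a potential $f(q,\theta)$, set $\mathcal Wf=(Jf_q,\nabla Jf)$. Its vector part is curl-free. Write $\chi$ for $\chi(r/t)$. From $\Delta(r^{-1/2}g)=r^{-1/2}\big(g_{rr}+r^{-2}(g_{\theta\theta}+g/4)\big)$ we get the exact identity
$$(\partial_t+L)\mathcal Wf=\Big(r^{-1/2}\big[(\chi_t+2\chi_r)f_q+\chi_{rr}f+\chi r^{-2}(f_{\theta\theta}+\tfrac14f)\big],\ \nabla(r^{-1/2}\chi_tf)\Big). \tag{5.5}$$

Suppose that $f_q\in\mathcal X$, and that $f$ and each of its derivatives has $L^2$ norm $\lesssim t^\nu$ on $\{|q|\le t\}$. Derivatives of $\chi$ are supported where $|q|\approx t$, and there $f_q$ and its derivatives have $L^2$ norm $\lesssim t^{-3/4}$. Hence
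$$\mathcal Wf=(Jf_q)\mathbf e+O(t^{\nu-1}),\qquad(\partial_t+L)\mathcal Wf=O(t^{\nu-2}). \tag{5.6}$$

### 5.3. Localized data

The function $\Psi_0$ in (1.4) is the convolution of a Schwartz function with a one-sided kernel $|q|^{-1/2}$. Therefore
$$|\partial_q^j\partial_\theta^l\Psi_0|\lesssim\langle q\rangle^{-1/2-j}.$$
So $F\in\mathcal X$, and (5.6) applies to $\Psi_0$ with $\nu=\frac14$.

By (F4), $U_{\rm lin}-\mathcal W\Psi_0$ tends to zero in $L^2$. By (5.6), its image under $\partial_t+L$ is $O(t^{-7/4})$. Integrating Duhamel's formula from $t=\infty$ gives
$$U_{\rm lin}=(JF)\mathbf e+O(t^{-3/4}). \tag{5.7}$$

Let $\vartheta(t)$ be smooth, equal to 0 for $t\le1$ and to 1 for $t\ge2$. With $\Gamma$ defined from $\tau_0=0$, set
$$U_a=U_{\rm lin}+\vartheta\,\mathcal W\Gamma .$$
For $t\le2$, the second term and its time derivative are $O(\varepsilon)$, so $\operatorname{Res}(U_a)=O(\varepsilon)$.

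For $t\ge2$, (5.6) and (5.7) give $U_a=(JA)\mathbf e+O(t^{-3/4})$, and
$$(\partial_t+L)U_a=\varepsilon^2\mathcal W\Gamma_\tau+O(\tau^{1/2}t^{-7/4})=\varepsilon^2(JA_\tau)\mathbf e+O(\varepsilon t^{-5/4}).$$
By (5.4) and (1.3), $\operatorname{Res}(U_a)=O(\varepsilon t^{-5/4})$, whose time integral is $O(\varepsilon)$. Moreover,
$$\varepsilon\int_0^{T/\varepsilon^2}|U_a|_\sigma\,dt\lesssim\varepsilon\int_0^{T/\varepsilon^2}(1+t)^{-1/2}\,dt\lesssim1 .$$
Since $U_a(0)=(\zeta_0,\nabla\psi_0)$, Proposition 4.1 applies. As $\vartheta\mathcal W\Gamma=J(A-F)\mathbf e+O(\varepsilon)$, we obtain (1.5). Then (5.7) gives (1.6).

### 5.4. Ring data

Now $t\approx\varepsilon^{-2}$. Elements of $\mathcal X$ are integrable in $q$, so $\Psi_0=-\int_q^\infty F$ is bounded together with its derivatives. Put $U_a=\mathcal W(\Psi_0+\Gamma)$. By (5.6) with $\nu=\frac12$,
$$U_a=(JA)\mathbf e+O(\varepsilon),\qquad(\partial_t+L)U_a=\varepsilon^2(JA_\tau)\mathbf e+O(\varepsilon^3).$$
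Thus $|U_a|_\sigma\lesssim\varepsilon$, and (5.4) gives $\operatorname{Res}(U_a)=O(\varepsilon^3)$. Proposition 4.1 proves the Sobolev estimate of Theorem 2. The data (1.8) are admissible because they give exactly $U_a(t_0)$.

### 5.5. The pointwise estimate

Consider either Theorem 1 or the data (1.8), with $\tau_0\le\tau\le T$ and $\tau_0>0$. The function $\rho=\zeta-JA$ satisfies $\|\rho\|_2\lesssim\varepsilon$. By (4.3), it also satisfies $\|\partial_\theta\rho\|_0\lesssim1$.

Let $f(r,\theta)$ be $r^{1/2}\rho$ multiplied by a cutoff that vanishes for $r\le1$ and equals 1 for $r\ge2$. In $L^2(\mathbb R\times S^1,dr\,d\theta)$,
$$\|f\|+\|f_{rr}\|+\varepsilon\|f_\theta\|\lesssim\varepsilon .$$
Fourier inversion and the Cauchy–Schwarz inequality give
$$\|f\|_{L^\infty}\lesssim\varepsilon\Big(\sum_{n\in\mathbb Z}\int_{\mathbb R}\frac{d\kappa}{(1+\kappa^2+\varepsilon|n|)^2}\Big)^{1/2}\lesssim\varepsilon^{1/2}.$$
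Hence $|\rho|\lesssim\varepsilon^{3/2}$ for $r\ge t/4$. Finally, $\varepsilon H=t^{-1/2}A$, and (5.3) gives $|JA-\varepsilon H|\lesssim t^{-5/4}$. This proves (1.7) and completes the proofs of Theorems 1 and 2. ∎

## 6. Proof of Theorem 4

Put $A=\Psi_q$, which is bounded in $\mathcal X$. Here $t\approx\varepsilon^{-2}$, so $|\nabla\Theta|\lesssim\varepsilon$ on the support of $\chi$. The rules (5.1) therefore hold for all $f\in H^\infty(\mathbb R\times S^1)$, with $O(t^{-1})$ replaced by $O(\varepsilon)$. Formula (5.2) is unchanged, and (5.4) holds with $\nu=\frac12$.

In (5.5) with $f=\Psi$, every term is $O(\varepsilon^3)$ except the one containing $f_{\theta\theta}$, which equals $\varepsilon^{-2}r^{-2}JZ_q$. Since $Z_{qq}=A_{\Theta\Theta}$, integration by parts gives
$$\int\langle q\rangle Z_q^2\le\|Z\|_{L^2}\big(\|Z_q\|_{L^2}+\|\langle q\rangle A_{\Theta\Theta}\|_{L^2}\big)\lesssim1,$$
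and likewise for derivatives of $Z$. On the support, $|t^2/r^2-1|\lesssim(|q|/t)^{1/2}$. So we may replace $r^{-2}$ by $t^{-2}$, and
$$(\partial_t+L)\mathcal W\Psi=\varepsilon^2(JA_\tau)\mathbf e+\frac{\varepsilon^2}{\tau^2}(JZ_q)\,(1,0)+O(\varepsilon^3). \tag{6.1}$$

The new term is not parallel to $\mathbf e$, so we add a corrector. Let $Z^\flat$ be the part of $Z$ with $q$-frequencies of modulus at least $\varepsilon$. In every Sobolev norm on $\mathbb R\times S^1$,
$$\|Z^\flat\|\lesssim1,\qquad\|Z^\flat_q-Z_q\|\lesssim\varepsilon,\qquad\|Z^\flat_\tau\|\lesssim\varepsilon^{-1}.$$
The last bound holds because $Z_{q\tau}=\Psi_{\tau\Theta\Theta}$ is bounded in $H^\infty$, by (1.9). Set
$$U_a=\mathcal W\Psi+\frac{\varepsilon^2}{2\tau^2}(JZ^\flat,0)=(JA)\mathbf e+O(\varepsilon).$$
Applying $\partial_t+L$ to the corrector gives $\frac{\varepsilon^2}{2\tau^2}(JZ_q)(-1,\omega)+O(\varepsilon^3)$. Adding (6.1),
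$$(\partial_t+L)U_a=\varepsilon^2J\Big(A_\tau+\frac{Z_q}{2\tau^2}\Big)\mathbf e+O(\varepsilon^3).$$
By (5.4) and the $q$-derivative of (1.9), $\operatorname{Res}(U_a)=O(\varepsilon^3)$. Proposition 4.1 finishes the proof. ∎

*Existence of profiles.* Suppose $\Psi$, $q\Psi_q$ and $Z$ belong to $H^\infty$ at $\tau_0$. In (1.9), replace $Z$ by $M_\delta\Psi$, where $M_\delta=\partial_q(\partial_q^2-\delta^2)^{-1}\partial_\Theta^2$ is skew-adjoint. The energy method gives local $H^\infty$ bounds for $\Psi$, uniformly in $\delta$.

The function $\tau^2\Psi_\tau$ solves the linearized equation with source $-\frac98\tau^{1/2}\Psi_q^2-\frac\tau3\Psi_{qqq}$. It is therefore bounded in $H^\infty$, and by the equation so is $M_\delta\Psi$. The symbol of $[q\partial_q,M_\delta]$ is bounded in modulus by that of $M_\delta$, so $q\Psi_q$ also solves the linearized equation with a bounded source. Letting $\delta\to0$ gives a solution in the class of Theorem 4.

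## 7. Proof of Theorem 3

By (1.7) and the continuity statement of Lemma 5.1, it suffices to prove the bound for the solution $H$ of (1.2) with $H(1)=S_b$. We use modulation theory. Errors of the same square-root type occur for KdV solitons in slowly varying media [5, 14].

In this section only, let $x=\sqrt{3b}\,q$ and $t=t_0\tau$, where $t_0=(3b)^{3/2}/6$. Write $H=\frac{2b}3u(t,x)$. Then
$$u_t+\frac u{2t}+(u_{xx}+u^2)_x=0,\qquad u(t_0)=Q_1,\qquad Q_c=\tfrac{3c}2\operatorname{sech}^2(\sqrt c\,x/2).$$
Let $c(t)=(t_0/t)^{2/3}$. We prove that, for large $t_0$ and a suitable function $y(t)$,
$$\|u(t,\cdot+y(t))-Q_{c(t)}\|_{H^1}\le C_T\,t_0^{-1/2},\qquad t_0\le t\le Tt_0. \tag{7.1}$$
Scaling back, the uniform error in $H$ is then $O(b\,t_0^{-1/2})=O(b^{1/4})$, as required.

**Modulation.** Write $Q=Q_{c(t)}$, $\mathcal L=-\partial_x^2+c-2Q$, and $\|\cdot\|$ for the $H^1$ norm. We have $Q''=cQ-Q^2$ and
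$$\int u^2=6t_0/t=\int Q^2 .$$
While $u$ is close to a translate of $Q$, choose $y$ so that $w=u(t,\cdot+y)-Q$ is orthogonal to $Q'$. Equality of the $L^2$ norms gives $\langle w,Q\rangle=O(\|w\|^2)$. The equation for $w$ is
$$w_t=(\mathcal Lw-w^2)_x+(\dot y-c)(Q+w)_x-\frac{Q+w}{2t}-\dot c\,\partial_cQ. \tag{7.2}$$
Differentiating the orthogonality condition gives $|\dot y-c|\lesssim\|w\|+t_0^{-1}$.

**The energy defect.** Let $\mathcal H(u)=\int(\frac12u_x^2-\frac13u^3)$ and $d=\mathcal H(u)-\mathcal H(Q)$. By (F5),
$$d=\tfrac12\langle\mathcal Lw,w\rangle-\tfrac13\int w^3\approx\|w\|^2 .$$
For both $v=u$ and $v=Q$ we have $\frac d{dt}\mathcal H(v)=-\frac1{2t}\int(v_x^2-v^3)$. For $v=Q$ this follows from $\mathcal H'(Q)=-cQ$ and the value of $\int Q^2$. Expanding in $w$ gives
$$\dot d=\frac1{2t}\langle Q^2,w\rangle+O(\|w\|^2/t). \tag{7.3}$$

**Removing the linear term.** Let $p=Q+2xQ'$. Direct computation gives
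$$\langle p,Q\rangle=0,\qquad\mathcal Lp=3Q^2-4cQ .$$
Let $g(x)=\chi_0(x/t_0)\int_0^xp$, where $\chi_0\in C_c^\infty$ equals 1 near 0. Then
$$\|g\|_{L^\infty}\lesssim1,\qquad\|g\|_{L^2}+\|\partial_cg\|_{L^2}\lesssim t_0^{1/2},\qquad\|g'-p\|_{H^2}\lesssim t_0^{-1/2}.$$
Pair (7.2) with $g$. The terms carrying $1/t$ or $\dot c$ are $O(t_0^{-1}+t_0^{-1/2}\|w\|)$. Therefore
$$\begin{aligned}\frac d{dt}\langle w,g\rangle&=-\langle w,\mathcal Lg'\rangle+\langle w^2,g'\rangle-(\dot y-c)\langle Q+w,g'\rangle+O(\|w\|^2+t_0^{-1})\\&=-3\langle Q^2,w\rangle+O(\|w\|^2+t_0^{-1}).\end{aligned}$$

Set $\tilde d=d+\langle w,g\rangle/(6t)$. Since $|\langle w,g\rangle|/t\lesssim t_0^{-1/2}\|w\|$, we have $\|w\|^2\lesssim\tilde d+C/t_0$. The linear term in (7.3) cancels, and
$$\frac d{dt}\tilde d\lesssim\frac1t\Big(\tilde d+\frac C{t_0}\Big),\qquad\tilde d(t_0)=0 .$$
Gronwall's inequality gives $\|w\|^2\le C_T/t_0$. For large $t_0$ this keeps $u$ close to a translate of $Q$ throughout $[t_0,Tt_0]$, which proves (7.1). ∎

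## 8. Concluding remarks

**The Boussinesq model of [7].** The same argument covers the well-posed equation $u_{tt}-\Delta u-\Delta u_{tt}=\Delta(u^2)$, for which the question was posed there. Put $u=\frac32\varepsilon\zeta(\varepsilon t/\sqrt3,\varepsilon x/\sqrt3)$ and $\tilde K=(1-\varepsilon^2\Delta/3)^{-1/2}$, and use the first-order form
$$\zeta_t+\tilde K\operatorname{div}v=0,\qquad v_t+\tilde K\nabla(\zeta+\tfrac32\varepsilon\zeta^2)=0,\qquad\operatorname{curl}v=0 .$$
The energy $\sum_{|\alpha|\le N}\int\big((1+3\varepsilon\zeta)|\partial^\alpha\zeta|^2+|\partial^\alpha v|^2\big)$ satisfies the inequality of Proposition 3.1, by Leibniz's rule.

Take $U=(\zeta+\frac34\varepsilon\zeta^2,v)$, and replace $B$ by the symmetric form $\frac32c\,(\operatorname{div}u',\nabla c')$. Then $\|\operatorname{Res}(U)\|_s\lesssim\varepsilon^2m$, which has time integral $O(\varepsilon)$, and (5.4) is unchanged. So the existence statements and Sobolev estimates of Theorems 1, 2 and 4 hold with $(\zeta,v)$ in place of $(\zeta,\nabla\psi)$.

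**What is not proved.** The slow time $T$ is arbitrary but fixed as $\varepsilon\to0$, so we do not obtain global existence. Theorem 3 starts from a ring that is already solitary. Theorem 1 reduces the question of which localized disturbances produce solitary rings to a question about (1.3) alone, which we have not addressed.
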